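# ON TALAGRAND'S INEQUALITY FOR CERTIFIABLE FUNCTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bentkus [*Ann. Probab.* **32** (2004) 1650–1673] showed that the tails in Hoeffding's inequalities are at most a constant times binomial or Poisson tails, and he anticipated similar comparisons for the concentration of measure. We prove such a comparison, with constant one, in the setting of Talagrand's inequality for certifiable functions. Let $A$ be a set in an arbitrary product probability space, and suppose that membership in $A$ can always be certified by $s$ coordinates. If a Poisson variable $\eta$ satisfies $\mathbb P(A)=\mathbb P\{\eta\ge s\}$, then the Hamming $j$-neighborhood of $A$ has measure at least $\mathbb P\{\eta\ge s-j\}$. This is the best possible bound for every $s$, every $j$ and every value of $\mathbb P(A)$. We also describe all limiting laws of configuration functions, and we find the largest possible upper and lower tails of an integer-valued self-bounding function with a given mean. The results follow from one martingale inequality. For increasing sets and functions they extend to strongly Rayleigh measures.

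## 1. Introduction and results

We begin with an example. Take a family of subsets of a finite set that is closed under taking subsets. Retain the elements independently, with arbitrary probabilities, and let $Z$ be the size of the largest member of the family that is retained entirely. If the family contains all subsets, then $Z$ is a sum of Bernoulli variables. Other families give the matching number of a random graph or the rank of a random subset of a matroid. Write $\eta_\lambda$ for a Poisson variable with mean $\lambda$. If $\mathbb P\{Z\ge m\}=\mathbb P\{\eta_\lambda\ge m\}$ for one integer $m\ge1$, then, for integer $k$,

$$
\mathbb P\{Z\ge k\}\le\mathbb P\{\eta_\lambda\ge k\}\quad(k\ge m),\qquad
\mathbb P\{Z\le k\}\le\mathbb P\{\eta_\lambda\le k\}\quad(k<m).\tag{1.1}
$$

In particular, if the integer $m$ is a median of $Z$, then

$$
\mathbb P\{Z\ge k\}\le\mathbb P\{\eta_{m+\log 2}\ge k\}\quad(k>m),\qquad
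\mathbb P\{Z\le k\}\le\mathbb P\{\eta_{m-1/3}\le k\}\quad(0\le k<m).\tag{1.2}
$$

Both statements are cases of Theorem 1.2. Below we state the general results, compare them with earlier work and describe the method. Theorem 1.1 is the main result.

For integer $k\ge1$ put

$$
G_k(\lambda)=\mathbb P\{\eta_\lambda\ge k\},\qquad \pi_k(\lambda)=\mathbb P\{\eta_\lambda=k\}=G_k(\lambda)-G_{k+1}(\lambda),
$$

with $G_k(\infty)=1$ and $\pi_k(\infty)=0$. The function $G_k$ is an increasing homeomorphism of $[0,\infty]$ onto $[0,1]$.

Let $\Omega=\Omega_1\times\dots\times\Omega_n$ carry a product probability measure $\mathbb P$. Let $d(x,y)$ be the number of coordinates in which $x$ and $y$ differ. For $A\subset\Omega$, let $A_j$ be the set of points $y$ such that $d(x,y)\le j$ for some $x\in A$. Sets and functions are assumed measurable. For Borel subsets of Polish spaces the sets $A_j$ are measurable after completion, which suffices.

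We say that $A$ has *certificates of size* $s$ if for each $x\in A$ there is a set $I$ of at most $s$ indices such that every point agreeing with $x$ on $I$ lies in $A$.

**THEOREM 1.1.** *Assume that $A$ has certificates of size $s\ge1$, and define $\lambda$ by $\mathbb P(A)=\mathbb P\{\eta_\lambda\ge s\}$. Then*

$$
\mathbb P(A_j)\ge\mathbb P\{\eta_\lambda\ge s-j\}\qquad\text{for }j=0,1,\dots,s-1.\tag{1.3}
$$

*For all $s$, $j$ and $0<\lambda<\infty$, the right-hand side is the infimum of $\mathbb P(A_j)$ over all product spaces and all such sets $A$.*

In applications one usually has a real function $Z$ with $|Z(x)-Z(y)|\le d(x,y)$ such that $A=\{Z\ge b\}$ has certificates of size $s$. Then $A_j\subset\{Z\ge b-j\}$, and so

$$
\mathbb P\{Z\ge b\}=\mathbb P\{\eta_\lambda\ge s\}\quad\text{implies}\quad
\mathbb P\{Z\ge b-j\}\ge\mathbb P\{\eta_\lambda\ge s-j\}.\tag{1.4}
$$

A function $Z\ge0$ on $\Omega$ is *self-bounding* if there are functions $Z_i$, not depending on the $i$th coordinate, such that

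$$
0\le Z-Z_i\le1,\qquad \sum_{i=1}^n(Z-Z_i)\le Z.\tag{1.5}
$$

The standard examples are the *configuration functions*. Here one has a family of partial configurations $(x_i)_{i\in I}$, closed under restriction, and $Z(x)$ is the largest $|I|$ for which $(x_i)_{i\in I}$ belongs to the family. To check (1.5), let $Z_i$ be the same maximum over sets $I$ not containing $i$. The opening example is of this kind. So are the length of the longest increasing subsequence and the Vapnik–Chervonenkis dimension of a sample.

Given a random variable $Z$ with values in $\{0,1,2,\dots\}$, define $\lambda_k\in[0,\infty]$ by

$$
\mathbb P\{Z\ge k\}=G_k(\lambda_k),\qquad k=1,2,\dots.
$$

**THEOREM 1.2.** *If $Z$ is an integer-valued self-bounding function, then*

$$
\lambda_1\ge\lambda_2\ge\lambda_3\ge\cdots.\tag{1.6}
$$

*Conversely, every law on $\{0,1,2,\dots\}$ that satisfies (1.6) is a weak limit of laws of configuration functions of independent variables.*

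Thus (1.6) characterizes the weak closure of either class of laws. It solves, for these functions, the analogue of Hoeffding's problem, in which only the mean is known.

**COROLLARY 1.3.** *Let $Z$ be an integer-valued self-bounding function with $\mathbf EZ=\mu>0$, and let $k\ge0$ be an integer. If $k>\mu$, then*

$$
\mathbb P\{Z\ge k\}\le\mathbb P\{\eta_\alpha\ge k\},\qquad\text{where }\mathbf E\min\{\eta_\alpha,k\}=\mu.\tag{1.7}
$$

*If $k<\mu$, then*

$$
\mathbb P\{Z\le k\}\le\mathbb P\{\eta_\beta\le k\},\qquad\text{where }\mathbf E\max\{\eta_\beta,k\}=\mu.\tag{1.8}
$$

*Both bounds are the suprema over all such $Z$. Furthermore, $\mathbf E\varphi(Z)\le\mathbf E\varphi(\eta_\mu)$ for every convex $\varphi$.*

These results rest on an inequality for the boundary of an arbitrary set. Call the index $i$ *pivotal* at a point $x\in A$ if resampling the $i$th coordinate takes $x$ out of $A$ with positive probability. Let $h_A(x)$ be the number of pivotal indices at $x\in A$, and put $h_A=0$ outside $A$.

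**THEOREM 1.4.** *Let $A\subset\Omega$, let $k\ge1$ be an integer, and define $\lambda$ by $\mathbb P(A)=G_k(\lambda)$. Then*

$$
\mathbf E\max\{k,h_A\}\,\mathbb I\{h_A>0\}\ge k\,\pi_k(\lambda).\tag{1.9}
$$

*In particular, if $h_A\le k$, then*

$$
\mathbb P\{h_A>0\}\ge\pi_k(\lambda).\tag{1.10}
$$

We now turn to earlier work. The bounds of Hoeffding (1963) have the right exponent but miss a factor. Pinelis (1998) and Bentkus (2004) recovered that factor, up to a constant, by comparison with the tail of a model variable. Bentkus proposed to treat measure concentration in the same way, and he did so for separately Lipschitz functions in Bentkus (2007). That work, like the isoperimetric theorems of Harper (1966, 1999), gives deviations on the scale $\sqrt n$. The recent proof of Samuels' conjecture by Ling (2026) gives exact bounds for sums only.

The dimension-free scale $\sqrt s$ is due to Talagrand (1995). Under the assumptions of Theorem 1.1, his convex distance inequality gives

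$$
\mathbb P(A)\,\bigl(1-\mathbb P(A_{j-1})\bigr)\le\exp\{-j^2/(4s)\}.\tag{1.11}
$$

This is the form in which the inequality is commonly used in combinatorics; see Alon and Spencer (2016, Section 7.7) and Janson, Łuczak and Ruciński (2000, Theorem 2.29). Talagrand also gave variants with better exponents. For self-bounding functions, Boucheron, Lugosi and Massart (2000) proved that $\mathbf Ee^{tZ}\le\mathbf Ee^{t\eta_\mu}$, and McDiarmid and Reed (2006) treated larger classes.

All of these are exponential bounds, and they miss a factor just as Hoeffding's do. For example, let $\mathbb P(A)=1/2$, $j\sim t\sqrt s$ and $s\to\infty$. Then (1.11) bounds $1-\mathbb P(A_j)$ by $2e^{-t^2/4}$, whereas (1.3) gives the normal tail $1-\Phi(t)$. For $t=3$ these numbers are about $0.21$ and $0.0013$.

Inequalities for $h_A$ on the discrete cube go back to Margulis (1974) and Talagrand (1993). They were sharpened by Bobkov and Götze (1999) and by Tillich and Zémor (2000). Durcik, Ivanisvili, Roos and Xie (2026) proved a bound for $\mathbf E\sqrt{h_A}$ on the uniform cube that is attained by subcubes. Devroye and Lugosi (2008) obtained local tail bounds for configuration functions on the cube. To our knowledge, the exact dimension-free profiles (1.3) and (1.10) and the characterization (1.6) are new.

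Our bounds are optimal among those that do not depend on $n$ or on the marginal laws. We do not determine the optimal bounds for fixed $n$. Nor do we treat the full convex distance, or self-bounding functions that take noninteger values.

*On methods.* The proof follows the scheme of Bobkov (1997), put in martingale form by Barthe and Maurey (2000): one finds a function of the conditional probability of $A$ and of the conditional influences whose expectation increases as coordinates are revealed. The task is to construct a function that loses nothing in the Poisson model for any $k$.

As in Pinelis (1998) and Bentkus (2004), we work with truncated moments. We start from $x\mapsto\mathbf E(k-\eta_x)_+$. Revealing one Poisson point lowers $k$ by one, which amounts to applying $1+d/dx$. We encode an arbitrary jump of the martingale by an operator $1+v\,d/dx$ with a suitable weight $v$. The resulting functions stay convex up to their first zero, because these operators preserve polynomials with only real roots. Convexity then allows us to forget all but the $k-1$ largest weights.

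## 2. Some supplements and extensions

The following martingale inequality contains Theorem 1.4.

**THEOREM 2.1.** *Let $\mathcal F_0\subset\dots\subset\mathcal F_n$ be $\sigma$-algebras with $\mathcal F_0$ trivial. Let $A\in\mathcal F_n$ and $M_i=\mathbb P\{A\mid\mathcal F_i\}$. Assume that there are integrable $\xi_i\ge0$, not necessarily adapted, and $\mathcal F_{i-1}$-measurable real variables $\ell_i$ such that almost surely*

$$
\ell_i\le M_i\le\ell_i+\mathbf E(\xi_i\mid\mathcal F_i),\qquad i=1,\dots,n.\tag{2.1}
$$

*If $k\ge1$ is an integer and $\mathbb P(A)=G_k(\lambda)$, then*

$$
\mathbf E\max\Bigl\{k\max_i\xi_i,\ \sum_i\xi_i\Bigr\}\ge k\,\pi_k(\lambda).\tag{2.2}
$$

A probability measure on $\{0,1\}^n$ is *strongly Rayleigh* if its generating polynomial does not vanish when all variables lie in the open upper half-plane. Examples are sampling without replacement, uniform spanning trees and determinantal measures with Hermitian kernels. In this setting we call $i$ pivotal at $x\in A$ if flipping $x_i$ takes $x$ out of $A$.

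**THEOREM 2.2.** *Let $\mathbb P$ be strongly Rayleigh. Then the inequalities of Theorems 1.1 and 1.4 hold for increasing sets $A$. The inequalities of Theorem 1.2 and Corollary 1.3 hold for nondecreasing integer-valued self-bounding functions $Z$.*

Pemantle and Peres (2014) proved concentration of Lipschitz functions under these measures, on a scale set by the total number of points. Adamczak and Polaczyk (2021) proved the convex distance inequality under additional conditions on the measure.

Theorem 1.4 also gives an exact version of the threshold theorem of Margulis (1974). Let $\mathbb P_p$ be the product measure on $\{0,1\}^n$ with $\mathbb P_p\{x_i=1\}=p$.

**COROLLARY 2.3.** *Let $A\subset\{0,1\}^n$ be increasing, nonempty and different from the whole cube. Assume that $h_A\ge k$ wherever $h_A>0$. Define $\lambda(p)$ by $\mathbb P_p(A)=G_k(\lambda(p))$. Then $\lambda(p)/p$ is nondecreasing on $(0,1)$.*

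The assumption holds for the event that the failed edges disconnect a $k$-edge-connected graph. Indeed, if restoring one edge reconnects the graph, then so does restoring any other edge of the same cut. For $A=\{x_1+\dots+x_n\ge k\}$ we have $\lambda(t/n)\to t$, so the corollary is sharp. For $p$ near $1$ the bound of Tillich and Zémor (2000) can be better.

Finally, Theorem 1.1 is related to the Kruskal–Katona theorem. Let $H$ be a nonempty family of $s$-element sets, $s\ge2$, and let $\partial H$ be the family of their $(s-1)$-element subsets. Let $A$ be the event that a $\mathbb P_p$-random set contains a member of $H$. Then $A_1$ is the event that it contains a member of $\partial H$. Letting $p\to0$ in (1.3) gives

$$
(s-1)!\,|\partial H|\ge(s!\,|H|)^{(s-1)/s},
$$

which is the asymptotic form of that theorem. So (1.3) joins the Kruskal–Katona bound for very rare events to the Gaussian bound for typical ones.

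## 3. Proofs

Fix an integer $k\ge1$ and write $x_+=\max\{x,0\}$. Consider the entire function

$$
L(x)=e^{-x}\sum_{j=0}^{k-1}(k-j)\frac{x^j}{j!}.
$$

Differentiation gives

$$
L'(x)=-e^{-x}\sum_{j=0}^{k-1}\frac{x^j}{j!},\qquad L''(x)=\frac{x^{k-1}e^{-x}}{(k-1)!}.\tag{3.1}
$$

For $0\le r\le k$, let $U_r$ be the set of lists $u=(u_1,\dots,u_r)$ of nonnegative numbers with

$$
R_u:=k-u_1-\dots-u_r\ge0.
$$

For $u\in U_r$ put

$$
L_u=\Bigl(1+u_1\frac d{dx}\Bigr)\cdots\Bigl(1+u_r\frac d{dx}\Bigr)L.
$$

By (3.1) we have $L(x)=k-x+x^{k+1}/(k+1)!+O(x^{k+2})$. Hence

$$
L_u(0)=R_u,\qquad L_u'(0)=-1+u_1\cdots u_r\,\mathbb I\{r=k\}.\tag{3.2}
$$

Let $a_u$ be the first zero of $L_u$ in $[0,\infty)$, with $a_u=\infty$ if there is none. Define

$$
T_u(x)=\begin{cases}R_u-x,&x<0,\\ L_u(x),&0\le x<a_u,\\ 0,&x\ge a_u,\end{cases}
$$

and

$$
K_u(q)=\inf_{x\in\mathbb R}\{T_u(x)+q(x-R_u)\},\qquad0\le q\le1.\tag{3.3}
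$$

These functions do not depend on the order of the entries of $u$. We write $(u,v)$ for the list $u$ with the entry $v$ appended. Section 4 establishes the following three properties.

**(a)** $K_u$ is continuous and concave, $0\le K_u\le k$, and $K_u(0)=K_u(1)=0$. If all entries of $u$ are zero, then $K_u(1-G_k(\lambda))=k\pi_k(\lambda)$.

**(b)** If $u'\in U_{k-1}$ is obtained from $w\in U_k$ by deleting one entry, then $K_w\le K_{u'}$.

**(c)** If $u\in U_{k-1}$, $c$ is a constant and $Y$ is a random variable with $0\le Y\le\min\{1,c\}$, then

$$
K_u(\mathbf EY)\le\mathbf E\sup_{0\le v\le R_u}\{K_{(u,v)}(Y)+v(c-Y)\}.
$$

**PROOF OF THEOREM 2.1.** Call a sequence $\mathbf v=(v_1,\dots,v_i)$ of nonnegative numbers *admissible* if any $k$ or fewer of its terms have sum at most $k$. Let $u(\mathbf v)\in U_{k-1}$ consist of its $k-1$ largest terms, completed by zeros if $i<k-1$. For $0\le y\le1$ and $d_j\ge0$ put

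$$
B_i(y;d_1,\dots,d_i)=\sup_{\mathbf v}\Bigl\{K_{u(\mathbf v)}(y)+\sum_{j=1}^iv_jd_j\Bigr\},
$$

where the supremum is over admissible sequences of length $i$. A supremum of continuous functions is Borel, so $B_i$ is Borel.

Let $i\ge1$ and let $c$ be a constant. Consider integrable nonnegative variables $Y,D_1,\dots,D_i$ with $Y\le\min\{1,c\}$ and $D_i\ge c-Y$. We claim that

$$
B_{i-1}(\mathbf EY;\mathbf ED_1,\dots,\mathbf ED_{i-1})\le\mathbf EB_i(Y;D_1,\dots,D_i).\tag{3.4}
$$

Fix an admissible $\mathbf v$ of length $i-1$ and put $u=u(\mathbf v)$. For $0\le v\le R_u$ the sequence $(\mathbf v,v)$ is admissible. The list $u(\mathbf v,v)$ is obtained from $(u,v)$ by deleting a smallest entry. By (b),

$$
B_i(Y;D_1,\dots,D_i)\ge\sum_{j<i}v_jD_j+\sup_{0\le v\le R_u}\{K_{(u,v)}(Y)+v(c-Y)\}.
$$

By (c), the expectation of the right-hand side is at least $\sum_{j<i}v_j\mathbf ED_j+K_u(\mathbf EY)$. Taking the supremum over $\mathbf v$ proves (3.4).

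Now put $Y_i=1-M_i$ and $D_{j,i}=\mathbf E(\xi_j\mid\mathcal F_i)$. Apply (3.4) to the regular conditional law of $(Y_i,D_{1,i},\dots,D_{i,i})$ given $\mathcal F_{i-1}$, with $c=1-\ell_i$. Its assumptions hold by (2.1). The conditional means of $Y_i$ and $D_{j,i}$ are $Y_{i-1}$ and $D_{j,i-1}$. Therefore

$$
\mathbf EB_i(Y_i;D_{1,i},\dots,D_{i,i})
$$

is nondecreasing in $i$. By (a), it equals $k\pi_k(\lambda)$ for $i=0$. Since $Y_n\in\{0,1\}$, the $K$ term vanishes for $i=n$. We obtain

$$
k\pi_k(\lambda)\le\mathbf E\sup_{\mathbf v}\sum_jv_jD_{j,n}\le\mathbf E\sup_{\mathbf v}\sum_jv_j\xi_j.\tag{3.5}
$$

The polytope $\{w\in[0,1]^n:\sum w_j\le k\}$ is the convex hull of the indicator vectors of sets with at most $k$ elements. So $\sum v_jw_j\le k$ on this polytope for every admissible $\mathbf v$. By homogeneity,

$$
\sum_jv_j\xi_j\le\max\Bigl\{k\max_j\xi_j,\ \sum_j\xi_j\Bigr\}.
$$

Together with (3.5) this gives (2.2). $\square$

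**PROOF OF THEOREM 1.4.** Let $\mathcal F_i$ be generated by the first $i$ coordinates. Let $\xi_i$ be the indicator of the event that $x\in A$ and $i$ is pivotal at $x$. Fix the first $i-1$ coordinates. Write $y$ for the $i$th coordinate and $z$ for the remaining ones, and put $g(y)=\mathbf E_z\mathbb I_A(y,z)$, so that $M_i=g(y)$. Let $\ell_i$ be the essential infimum of $g$. It is $\mathcal F_{i-1}$-measurable, since $1-\ell_i$ is a limit of $L^p$ norms of $1-g$.

Take $E\subset\Omega_i$ of positive measure, and write $\operatorname{av}_E$ for the average over $y'\in E$. The difference $\mathbb I_A(y,z)-\operatorname{av}_E\mathbb I_A(y',z)$ is at most $1$, and it can be positive only if $\xi_i(y,z)=1$. Hence

$$
g(y)-\operatorname{av}_Eg\le\mathbf E_z\xi_i(y,z).
$$

Taking $E=\{g<\ell_i+\varepsilon\}$ and letting $\varepsilon\to0$ gives (2.1). The $\xi_i$ are indicators with sum $h_A$, so (2.2) is (1.9). The bound (1.10) follows at once. $\square$

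**PROOF OF THEOREM 1.1.** We first check that $A_j$ has certificates of size $s-j$ for $0\le j<s$. Let $y\in A_j$. Choose $x\in A$ with $d(x,y)\le j$ and a certificate $I$ for $x$. Choose $I'\subset I$ of size $(|I|-j)_+$ on which $x$ and $y$ agree. A point that agrees with $y$ on $I'$ differs from $x$ in at most $j$ coordinates of $I$. Such a point lies in $A_j$, so $I'$ is a certificate for $y$.

A pivotal index belongs to every certificate. Hence $h_{A_j}\le s-j$. Also, $h_{A_j}=0$ on $A_{j-1}$. Define $\nu_j$ by $\mathbb P(A_j)=G_{s-j}(\nu_j)$. For $1\le j<s$, the bound (1.10) gives

$$
\mathbb P(A_{j-1})\le\mathbb P(A_j)-\mathbb P\{h_{A_j}>0\}\le G_{s-j}(\nu_j)-\pi_{s-j}(\nu_j)=G_{s-j+1}(\nu_j).
$$

Thus $\nu_{j-1}\le\nu_j$. Since $\nu_0=\lambda$, this proves (1.3).

For the optimality, let $S_n=x_1+\dots+x_n$ on $\{0,1\}^n$ and $A=\{S_n\ge s\}$. Choose $p=p_n$ so that $\mathbb P_p(A)=G_s(\lambda)$. The Poisson limit theorem and monotonicity in $p$ give $np_n\to\lambda$. Hence

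$$
\mathbb P_{p_n}(A_j)=\mathbb P_{p_n}\{S_n\ge s-j\}\to G_{s-j}(\lambda).\qquad\square
$$

**PROOF OF THEOREM 1.2.** Let $A=\{Z\ge k\}$, and let $i$ be pivotal at $x\in A$. There is a point $x'$, differing from $x$ only in coordinate $i$, with $Z(x')\le k-1$. Then $Z_i(x)=Z_i(x')\le k-1$. By (1.5), we have $Z(x)=k$ and $Z(x)-Z_i(x)=1$. Consequently $h_A\le k$ and $\{h_A>0\}\subset\{Z=k\}$. By (1.10),

$$
\mathbb P\{Z\ge k+1\}\le G_k(\lambda_k)-\pi_k(\lambda_k)=G_{k+1}(\lambda_k).
$$

This proves (1.6).

Conversely, suppose that a law satisfies (1.6). Let $X_1,\dots,X_n$ be independent and uniform on $(0,n)$. Consider the partial configurations $(x_i)_{i\in I}$ with $x_i\le\lambda_{|I|}$ for all $i\in I$. By (1.6), this family is closed under restriction. Its configuration function is at least $k$ exactly when at least $k$ of the $X_i$ are at most $\lambda_k$. The probability of this event tends to $G_k(\lambda_k)$ as $n\to\infty$. $\square$

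The bounds (1.1) are a restatement of (1.6). For (1.2) we use the following result of Choi (1994): the solution of $G_k(\lambda)=1/2$ satisfies $k-1/3<\lambda\le k-1+\log2$. If $m$ is a median, it follows that $\lambda_{m+1}\le m+\log2$ and, for $m\ge1$, that $\lambda_m>m-1/3$. Now (1.6) gives (1.2).

**PROOF OF COROLLARY 1.3.** We have $\mu=\sum_{j\ge1}G_j(\lambda_j)$. By (1.6),

$$
\mu\ge\sum_{j=1}^kG_j(\lambda_k)=\mathbf E\min\{\eta_{\lambda_k},k\}\quad(k\ge1),\qquad
\mu\le k+\sum_{j>k}G_j(\lambda_{k+1})=\mathbf E\max\{\eta_{\lambda_{k+1}},k\}.
$$

Both expectations increase strictly with the Poisson parameter. So $\lambda_k\le\alpha$ if $k>\mu$, and $\lambda_{k+1}\ge\beta$ if $k<\mu$. These are (1.7) and (1.8).

The functions $\min\{S_n,k\}$ and $\max\{S_n,k\}$ are self-bounding; take $Z_i$ to be the value at $x_i=0$. Choosing $p$ so that the mean is $\mu$ and letting $n\to\infty$ shows that both bounds are optimal.

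Finally, the numbers $\delta_j=G_j(\mu)-\mathbb P\{Z\ge j\}$ have sum zero. By (1.6), there is a $j_0$ such that $\delta_j\le0$ for $j<j_0$ and $\delta_j\ge0$ for $j\ge j_0$. The increments $\Delta_j=\varphi(j)-\varphi(j-1)$ are nondecreasing. Hence

$$
\mathbf E\varphi(\eta_\mu)-\mathbf E\varphi(Z)=\sum_j(\Delta_j-\Delta_{j_0})\delta_j\ge0.\qquad\square
$$

**PROOF OF THEOREM 2.2.** We use three facts from Borcea, Brändén and Liggett (2009; see in particular Theorems 4.2 and 4.9). The class of strongly Rayleigh measures is closed under conditioning on the values of coordinates. Such measures are negatively associated: increasing functions of disjoint sets of coordinates have nonpositive covariance. Every such measure is the projection of a strongly Rayleigh measure on $\{0,1\}^{2n}$ under which the sum of the coordinates is constant. The added coordinates are never pivotal, so we may assume that $\sum x_i$ is constant.

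We reveal the coordinates in an adaptive order, following ideas of Feder and Mihail (1992) and Garbe and Vondrák (2018). Suppose that $i-1$ coordinates have been revealed, and condition on their values. The covariances of $\mathbb I_A$ with the remaining coordinates have sum zero. Reveal next the first remaining coordinate $\sigma$ whose covariance with $\mathbb I_A$ is nonnegative. Let $\xi_i$ be the indicator that $x\in A$ and $\sigma$ is pivotal at $x$.

If $x_\sigma$ is conditionally constant, take $\ell_i=M_{i-1}$. Otherwise $M_i$ takes values $g_0\le g_1$ according as $x_\sigma=0$ or $1$, and we take $\ell_i=g_0$. Let $\psi$ be the function $\mathbb I_A$ evaluated with $x_\sigma$ replaced by $0$. It is an increasing function of the other coordinates. Negative association gives

$$
\mathbf E(\psi\mid x_\sigma=1)\le\mathbf E(\psi\mid x_\sigma=0)=g_0.
$$

Therefore

$$
g_1-g_0\le\mathbf E(\mathbb I_A-\psi\mid x_\sigma=1)=\mathbf E(\xi_i\mid x_\sigma=1).
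$$

Thus (2.1) holds, and $\sum\xi_i=h_A$. Theorem 2.1 gives (1.9). The sets $A_j$ and $\{Z\ge k\}$ are increasing, so the other inequalities follow as before. $\square$

**PROOF OF COROLLARY 2.3.** The Margulis–Russo formula says that $p\,\frac d{dp}\mathbb P_p(A)=\mathbf Eh_A$. Under our assumption, (1.9) reads $\mathbf Eh_A\ge k\pi_k(\lambda)=\lambda G_k'(\lambda)$. Hence $p\lambda'(p)\ge\lambda(p)$. $\square$

## 4. Auxiliary results

We need an elementary fact. Let $g$ be positive, integrable, differentiable and log-concave on $(0,b)$, where $b\le\infty$. Then

$$
-g'(x)\int_x^bg(y)\,dy\le g(x)^2\qquad\text{for }0<x<b.\tag{4.1}
$$

This is clear if $g'(x)\ge0$. Otherwise, integrate the bound $g(y)\le g(x)\exp\{(y-x)g'(x)/g(x)\}$.

Write $F_u=-L_u'$ and $f_u=L_u''$. The functions $L_u$, $F_u$ and $f_u$ are polynomials times $e^{-x}$, and we give them the value $0$ at $\infty$.

**LEMMA 4.1.** *Let $u\in U_r$, $r\le k$, and $R_u>0$. There is a $b\in(0,\infty]$ such that*

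$$
f_u>0\text{ on }(0,b),\qquad F_u(b)=0,\qquad L_u(b)\le0.\tag{4.2}
$$

*For such a $b$ we have $a_u\le b$ and $F_u>0$ on $[0,b)$, and the ratio $L_u/F_u$ is nonincreasing on $[0,b)$.*

**PROOF.** First, the polynomial $e^xf_u(x)$ has only real roots. This holds for the empty list by (3.1). The operator $1+v\,d/dx$ replaces a polynomial factor $P$ by $(1-v)P+vP'$. For $v>0$ this is $ve^{-\gamma x}(e^{\gamma x}P)'$ with $\gamma=(1-v)/v$. If $P$ has degree $m$ and only real roots, then by Rolle's theorem the new polynomial has at least $m-1$ real roots, counted with multiplicity. Its degree is at most $m$, so all its roots are real. This is the classical Hermite–Poulain argument. It follows that $f_u$ is log-concave on every interval on which it is positive.

Next we draw consequences from (4.2), omitting the subscript $u$ on $f$ and $F$. Since $L_u(0)>0\ge L_u(b)$, we have $a_u\le b$. Also $F(x)=\int_x^bf>0$ on $[0,b)$. Put $H=f/F$. By (4.1),

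$$
-f'\le fH\qquad\text{on }(0,b).\tag{4.3}
$$

Hence $H'=(f'+fH)/F\ge0$, which means that $F$ is log-concave. Since $L_u(x)\le\int_x^bF$, applying (4.1) to $F$ gives

$$
HL_u\le F\qquad\text{on }[0,b).\tag{4.4}
$$

In particular, $(L_u/F)'=-1+HL_u/F\le0$.

It remains to prove (4.2), which we do by induction on $r$. For $r=0$ take $b=\infty$. Suppose that (4.2) holds for $u\in U_r$ with $r<k$, and let $0<v<R_u$; appending $v=0$ changes nothing. By (3.2) and (4.4), we have $H(0)\le1/R_u<1/v$. Let $b'$ be the first point of $[0,b)$ at which $H=1/v$, and put $b'=b$ if there is none. On $(0,b')$, the bound (4.3) gives

$$
f_{(u,v)}=f+vf'\ge f(1-vH)>0.
$$

If $b'<b$, then at the point $b'$ we have

$$
F_{(u,v)}=F(1-vH)=0,\qquad L_{(u,v)}=L_u-F/H\le0,
$$

where the inequality is (4.4). If $b'=b$, then $-F'/F=H<1/v$ on $[0,b)$, so $F$ cannot vanish at a finite point $b$. In this case $b'=\infty$, and $F_{(u,v)}$ and $L_{(u,v)}$ both vanish there. So (4.2) holds for $(u,v)$ with $b'$ in place of $b$. $\square$

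**LEMMA 4.2.** *For $u\in U_r$, $r\le k$, the function $T_u$ is nonnegative, convex and nonincreasing, and it tends to $0$ at $\infty$. If $r<k$ and $0\le v\le R_u$, then*

$$
T_{(u,v)}=(T_u+vT_u')_+,\tag{4.5}
$$

*where $T_u'$ is the right derivative.*

**PROOF.** If $R_u=0$, then $T_u(x)=(-x)_+$ and all claims are clear. Let $R_u>0$. The function $T_u$ is continuous. By Lemma 4.1 it is decreasing and strictly convex on $(0,a_u)$. By (3.2), its right slope at $0$ is at least its left slope $-1$. At a finite $a_u$, the left slope is nonpositive and the right slope is $0$. This proves the first assertion.

Let $r<k$. For $x<0$, both sides of (4.5) equal $R_u-v-x$. On $[0,a_u)$ we have

$$
T_u+vT_u'=L_{(u,v)}=F_u\cdot(L_u/F_u-v).
$$

The second factor is nonincreasing and starts at $R_u-v\ge0$. So on this interval $L_{(u,v)}$ is positive before $a_{(u,v)}$ and nonpositive from there on. If $a_u<\infty$, then $L_{(u,v)}(a_u)=-vF_u(a_u)\le0$. Hence $a_{(u,v)}\le a_u$, and both sides of (4.5) vanish for $x\ge a_u$. $\square$

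**LEMMA 4.3.** *Properties* (a) *and* (b) *hold.*

**PROOF.** By Lemma 4.2, $T_u(x)\ge(R_u-x)_+\ge q(R_u-x)$, so $K_u\ge0$. The choice $x=R_u$ in (3.3) gives $K_u\le T_u(0)\le k$. Letting $x\to\infty$ gives $K_u(0)=0$, and the choice $x=0$ gives $K_u(1)=0$. As an infimum of affine functions, $K_u$ is concave and upper semicontinuous. Being nonnegative and zero at the endpoints, it is continuous on $[0,1]$.

Suppose that all entries of $u$ are zero, and let $q=1-G_k(\lambda)$ with $0<\lambda<\infty$. By (3.1), we have $L'(\lambda)=-q$. So the infimum in (3.3) is attained at $x=\lambda$, and

$$
K_u(q)=\sum_{j=0}^{k-1}(\lambda-j)\frac{\lambda^je^{-\lambda}}{j!}=\frac{\lambda^ke^{-\lambda}}{(k-1)!}=k\pi_k(\lambda).
$$

For $\lambda=0$ and $\lambda=\infty$ both sides are zero. This proves (a).

For (b), write $w=(u',z)$, reordering the entries if necessary. By (4.5), together with the convexity and nonnegativity of $T_{u'}$, we have $T_w(x)\le T_{u'}(x+z)$. Also $x-R_w=(x+z)-R_{u'}$. Substituting in (3.3) gives $K_w\le K_{u'}$. $\square$

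The next lemma assigns a weight $v$ to a jump from $q$ to $y$.

**LEMMA 4.4.** *Let $u\in U_{k-1}$ and $0<q<1$. Then $K_u$ is differentiable at $q$. For every $y\in[0,q]$ there is a $v\in[0,R_u]$ such that*

$$
K_{(u,v)}(y)+v(q-y)=K_u(q)+K_u'(q)(y-q).\tag{4.6}
$$

**PROOF.** If $R_u=0$, then $K_u=0$ and we take $v=0$. Let $R_u>0$. The function $T_u$ has slope $-1$ up to and including $0$. It is strictly convex on $(0,a_u)$, and its slope tends to $0$ at $\infty$. Therefore the infimum in (3.3) is attained at a unique finite point $x$, with $0<x\le a_u$. Uniqueness of the minimizer implies that $K_u$ is differentiable at $q$, with $K_u'(q)=x-R_u$. So the right-hand side of (4.6) equals $T_u(x)+y(x-R_u)$.

It suffices to find $v\in[0,R_u]$ such that the convex function $Q=T_{(u,v)}$ satisfies

$$
Q(x)=T_u(x)-vq,\qquad -y\in\partial Q(x),\tag{4.7}
$$

where $\partial Q$ is the subdifferential. Indeed, the infimum defining $K_{(u,v)}(y)$ is then attained at $x$. It equals $T_u(x)-vq+y(x-R_u+v)$, which gives (4.6).

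If $x=a_u$, take $v=0$. Then $Q=T_u$, and $\partial Q(x)$ contains both $-q$ and $0$. Hence it contains $-y$.

If $x<a_u$, then $F_u(x)=q$ and $f_u(x)>0$. Take

$$
v=\min\Bigl\{\frac{q-y}{f_u(x)},\ \frac{L_u(x)}q\Bigr\}.
$$

By Lemma 4.1 and (3.2), we have $v\le L_u(x)/F_u(x)\le R_u$. Near $x$ we have $Q=(L_{(u,v)})_+$ by (4.5). Moreover,

$$
L_{(u,v)}(x)=L_u(x)-vq\ge0,\qquad L_{(u,v)}'(x)=-q+vf_u(x)\le-y.
$$

This gives the first part of (4.7). The smooth function $L_{(u,v)}$ touches the convex function $Q$ from below at $x$. Hence $-q+vf_u(x)\in\partial Q(x)$.

If $v=(q-y)/f_u(x)$, this subgradient is $-y$. Otherwise $Q(x)=0$, so $0$ is also a subgradient, and $-y$ lies between the two. In both cases (4.7) holds. $\square$

**LEMMA 4.5.** *Property* (c) *holds.*

**PROOF.** For $0\le y\le\min\{1,c\}$ put

$$
\Psi(y)=\sup_{0\le v\le R_u}\{K_{(u,v)}(y)+v(c-y)\}\ge0.
$$

We may assume that $0<\mathbf EY<1$, since otherwise $K_u(\mathbf EY)=0$. Let $y(t)$, $0<t<1$, be the nonincreasing rearrangement of $Y$. Put

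$$
q(t)=\frac1t\int_0^ty(\tau)\,d\tau,\qquad \Lambda(t)=tK_u(q(t)).
$$

Then $y(t)\le q(t)\le c$ and $q(t)\ge\mathbf EY$. Also, $tq'(t)=y(t)-q(t)$ almost everywhere.

In (3.3) it suffices to take $x\ge0$, so all slopes of $K_u$ are at least $-R_u$. By concavity, $K_u$ is therefore Lipschitz on $[\mathbf EY,1]$. Hence $\Lambda$ is locally absolutely continuous on $(0,1]$, with $\Lambda(0+)=0$ and $\Lambda(1)=K_u(\mathbf EY)$.

Let $t_0=\mathbb P\{Y=1\}$. On $(0,t_0]$ we have $q=1$ and $\Lambda=0$. For $t>t_0$ we have $0<q(t)<1$. For almost every such $t$, Lemma 4.4 and the bound $q(t)\le c$ give

$$
\Lambda'(t)=K_u(q(t))+K_u'(q(t))\,\bigl(y(t)-q(t)\bigr)\le\Psi(y(t)).
$$

Integrating, we obtain $K_u(\mathbf EY)\le\int_0^1\Psi(y(t))\,dt=\mathbf E\Psi(Y)$. $\square$
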